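\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bfm{{\mathbf m}}
\def\bfalp{{\boldsymbol \alpha}}
\def\bfbet{{\boldsymbol \beta}}
\def\bfgam{{\boldsymbol \gamma}}
\def\calI{{\mathcal I}}
\def\dbR{{\mathbb R}}\def\dbT{{\mathbb T}}\def\dbZ{{\mathbb Z}}
\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Vinogradov's mean value theorem]{Vinogradov's mean value theorem by lowering the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L15, 11L07, 11P55}
\keywords{Exponential sums, Vinogradov's mean value theorem, decoupling}

\begin{abstract}
We give a short, self-contained proof that Vinogradov's integral of degree $k$ satisfies
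$J_{s,k}(X)\ll X^s$ for $0<s<\frac12k(k+1)$. This contains Wooley's theorem on strongly diagonal
behaviour, with the factor $X^\eps$ removed, and implies the main conjecture. The proof reduces the
$r$-th moment in degree $k$ to the $(r-k)$-th moment in degree $k-1$.
\end{abstract}
\maketitle

\section{Introduction}
Let $J_{s,k}(X)$ count the solutions of the Vinogradov system
$$x_1^j+\ldots +x_s^j=y_1^j+\ldots +y_s^j\quad (1\le j\le k)$$
in positive integers not exceeding $X$. With $e(z)=e^{2\pi iz}$, orthogonality gives
\begin{equation}\label{1.1}
J_{s,k}(X)=\int_{[0,1)^k}\Bigl|\sum_{1\le x\le X}e(\alpha_1x+\ldots +\alpha_kx^k)\Bigr|^{2s}\d\bfalp ,
\end{equation}
and we take this as the definition for all real $s>0$. Put $\sigma_k=\frac12k(k+1)$. The \emph{main
conjecture} is equivalent to the assertion that the \emph{strongly diagonal} bound
$J_{s,k}(X)\ll X^{s+\eps}$ holds for $s\le \sigma_k$ and every $\eps>0$. By multigrade efficient
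congruencing, Wooley \cite[Theorems 1.1 and 1.3]{Woo2017} obtained this bound in a range that includes
the integers $s\le \sigma_k-\frac73k$ when $k\ge 7$, and the integers
$s\le \sigma_k-\frac13k-8k^{2/3}$ when $k$ is large. Our purpose is to give a simple proof of these
theorems, in the following stronger form.

\begin{theorem}\label{theorem1.1}
Let $k$ be a natural number, and suppose that $0<s<\frac12k(k+1)$. Then $J_{s,k}(X)\ll_{s,k}X^s$.
\end{theorem}

For $k\ge 3$, the account in \cite[\S1]{Woo2019} lists the bound without $X^\eps$ as known only for
$s\le k+1$ within this range, and we have not found the general case in the literature. For $k=2$,
estimates without loss are available even for arbitrary coefficients (see \cite{DFGGL2026, Du2026}).
A trivial estimate takes care of the remaining values of $s$.

\begin{corollary}\label{corollary1.2}
For all $s>0$ and $\eps>0$, one has
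$$J_{s,k}(X)\ll_{s,k,\eps} X^\eps \bigl(X^s+X^{2s-\frac12k(k+1)}\bigr).$$
\end{corollary}

This is the main conjecture, first proved by Wooley \cite{Woo2016} for $k=3$ and by Bourgain, Demeter
and Guth \cite{BDG2016} for $k\ge 4$. Wooley \cite{Woo2019} gave another proof by nested efficient
congruencing. The simplest earlier proof known to us is that of Guo, Li, Yung and Zorin-Kranich
\cite{GLYZ2021}. They introduce asymmetric bilinear mean values, each depending on two scales. These are
estimated using the theorem in every degree below $k$, after it has been extended to general curves with
torsion and a transversality determinant has been computed. The outcome is a system of $k-1$ coupled
inequalities, which must then be analysed.

The proof below has a single sequence of ordinary mean values, indexed by one scale. It uses only the
degree $k-1$ and only the moment curve. It produces one recursive inequality, namely (\ref{5.1}), which is
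settled by direct induction. Beyond the basic facts of Fourier series, the only analytic result quoted is
the Hausdorff--Young inequality. We should add that \cite{BDG2016} and \cite{GLYZ2021} establish an
$\ell^2$ decoupling inequality over $\dbR$, which we neither need nor prove. Our inductive statement is a
$p$-adic inequality of $\ell^r$ type.

The strategy rests on the fact that $r-\sigma_k$ is unchanged when $(k,r)$ is replaced by $(k-1,r-k)$.
Split the exponential sum into pieces $f_I$, indexed by the residue classes $I$ modulo a power of a fixed
prime. In \S3 we bound its $r$-th moment in terms of the $(r-k)$-th moment of $\sum_I|f_I|^{r/(r-k)}$.
Passing from $f_I$ to $|f_I|$ has the effect of Weyl differencing: the oscillating part of any function of
$|f_I|$ is an object of degree $k-1$, to which the inductive hypothesis applies. After a truncation, the
remaining part is dominated by the corresponding functions for the next power of the prime. This is
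carried out in \S4. We close the induction in \S5, and deduce Theorem \ref{theorem1.1} in \S6.

Several ingredients are borrowed. The division into an oscillating part and an averaged part is the
high-low method of Guth, Maldague and Wang \cite{GMW2024}, adapted to the $p$-adic parabola in
\cite{GLY2023} and given a telescoping form in \cite{DFGGL2026, LY2026}. The closest antecedent of \S4 is
the work of Maldague \cite{Mal2022} and of Guth and Maldague \cite{GM2022, GM2023}, who treat the high
part of a square function for the moment curve by estimates for cones. Decoupling is applied to sums of
planks in a related way in \cite{GGW2024}. Lemma \ref{lemma3.1} combines the broad--narrow decomposition
of Bourgain and Guth \cite{BG2011} with the argument of Linnik's lemma. The integration over truncation
heights in \S4 is the device of the Marcinkiewicz interpolation theorem, and the last step of \S5 is the
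passage from curves to cones of \cite{PS2007, BD2015}. A $p$-adic decoupling formulation of Vinogradov's
problem may be found in \cite{CHLMRY2022}. What we believe to be new is the reduction from $(k,r)$ to
$(k-1,r-k)$, which assembles these ideas into a sharp induction with no pruning of wave packets.

\section{The underlying apparatus}
Let $k\ge 0$, and let $p$ be a prime. We work with continuous functions of
$\bfalp=(\alpha_0,\ldots ,\alpha_k)$ on the torus $\dbT^{k+1}=(\dbR/\dbZ)^{k+1}$, and write $\oint$ for the
integral over this torus. The \emph{frequencies} of a function are the vectors
$\bfm=(m_0,\ldots ,m_k)\in \dbZ^{k+1}$ at which its Fourier coefficient is non-zero. By Fej\'er's theorem,
a continuous function is a uniform limit of trigonometric polynomials having no other frequencies, so
frequencies may be manipulated just as for finite sums.

One change of variable is needed twice. Suppose that an invertible rational matrix $A$ maps every
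frequency of $F$ to an integer vector, and regard $F$ as a periodic function on Euclidean space. Then
$F(A^{\rm T}\bfalp)$ is again a function on the torus, with frequencies $A\bfm$. It has the same moments as
$F$, because the mean value of a periodic function is unaffected by an invertible linear substitution. We
refer to this as \emph{relabelling the frequencies by $A$}.

We identify $\bfm$ with the linear form $P\mapsto \bfm[P]$ on rational polynomials of degree at most $k$
for which $\bfm[t^j]=m_j$. Thus $\bfgam(x)=(1,x,\ldots ,x^k)$ is evaluation at $x$. Let $\calI_b$ be the set
of residue classes modulo $p^b$. For $I=\xi+p^b\dbZ\in \calI_b$, define the group
\begin{equation}\label{2.1}
L_k(I)=\{ \bfm\in \dbZ^{k+1}:\ \bfm[(t-\xi)^j]\in p^{jb}\dbZ\quad (0\le j\le k)\} .
\end{equation}
Its elements are the forms taking integer values on all polynomials of degree at most $k$ in the ring
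$\dbZ[(t-\xi)/p^b]$. This ring does not depend on the choice of $\xi\in I$, and it grows when $I$ shrinks.
Hence $L_k(I)$ is well defined, and $L_k(V)\subseteq L_k(I)$ whenever $V\subseteq I$. Plainly
$\bfgam(x)\in L_k(I)$ for $x\in I$. Also, on expanding $t^j$ in powers of $t-\xi$, we see that
\begin{equation}\label{2.2}
\bfm\equiv m_0\bfgam(\xi)\pmod{p^b}\qquad (\bfm\in L_k(I)).
\end{equation}

A \emph{family} of degree $k$ and depth $N$ consists of continuous functions $f_V$ $(V\in \calI_N)$ such
that every frequency $\bfm$ of $f_V$ satisfies
$$\bfm\in L_k(V)\quad \text{and}\quad p\nmid m_0.$$
The family is \emph{pure} if there is a single integer $u$, prime to $p$, such that all these frequencies
have $m_0\equiv u\pmod{p^{kN}}$. Given an exponent $r$, and an integer $b$ with $0\le b\le N$, we put
$$f_I=\sum_{\substack{V\in \calI_N\\ V\subseteq I}}f_V\quad (I\in \calI_b)\qquad \text{and}\qquad
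S_b=\sum_{I\in \calI_b}\oint |f_I|^r\d\bfalp .$$
The frequencies of $f_I$ lie in $L_k(I)$, and $S_0$ is the $r$-th moment of the complete sum $f_\dbZ$. By
H\"older's inequality,
\begin{equation}\label{2.3}
S_b\le p^{(r-1)(N-b)}S_N.
\end{equation}
The following improvement is the statement that we prove by induction on $k$.

\begin{theorem}\label{theorem2.1}
Let $k\ge 0$, let $r$ and $\lambda$ be real numbers with $r\ge \sigma_k+2$ and $\lambda>r-\sigma_k-1$, and
let $p>2(2k)^r$ be prime. Then the estimate
$$S_0\ll_{k,r,p,\lambda}p^{\lambda N}S_N$$
holds
\begin{enumerate}
\item[(a)] for all pure families of degree $k$ and depth $N$, if $\lambda\ge \frac12r-1$;
\item[(b)] for all families of degree $k$ and depth $N$, if $\lambda>\frac12r-1$.
\end{enumerate}
\end{theorem}

When $k=0$ this follows from (\ref{2.3}). Until the end of \S5, we therefore suppose that $k\ge 1$, that
the theorem holds in degree $k-1$, and that $r$, $p$, $\lambda$ satisfy the hypotheses of part (a). Write
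$$n=r-k\quad \text{and}\quad q=r/n.$$
Since $\sigma_k+2-2k=\frac12(k-1)(k-2)+1>0$, we have $r>2k$, so that $2n>r$ and $1<q<2$. Note also that
$p>k$ and $\lambda>1$. As $n-\sigma_{k-1}=r-\sigma_k\ge 2$ and $n<r$, we may fix $\mu$ with
\begin{equation}\label{2.4}
\max\{ \tfrac12n,\,n-\sigma_{k-1}\}-1<\mu<\lambda ,
\end{equation}
and part (b) is then available with $(k-1,n,\mu)$ in place of $(k,r,\lambda)$. Implicit constants, and the
constants $C_1$ and $C_2$ below, depend at most on $k$, $r$, $p$, $\lambda$ and $\mu$.

Let $D(N)$ be the least number such that $S_0\le D(N)S_N$ for all pure families of degree $k$ and depth
$N$. By (\ref{2.3}), one has $D(N)\le p^{(r-1)N}$. Translation-dilation invariance takes the following
form.

\begin{lemma}\label{lemma2.2}
Let $b\ge 0$, $c\ge 1$ and $b+c\le N$. If the frequencies of a family of depth $N$ all have the same value
of $m_0$ modulo $p^{kc}$, then $S_b\le D(c)S_{b+c}$.
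\end{lemma}

\begin{proof}
Fix $I=\xi+p^b\dbZ$, and define $A$ by $(A\bfm)[P]=\bfm[P((t-\xi)/p^b)]$. This map is invertible and
preserves $m_0$. The classes $V\in \calI_{b+c}$ contained in $I$ are $V=\xi+p^bW$, with
$W=\eta+p^c\dbZ\in \calI_c$. For $\bfm\in L_k(V)$ we have
$$(A\bfm)[(t-\eta)^j]=p^{-jb}\bfm[(t-\xi-p^b\eta)^j]\in p^{jc}\dbZ\quad (0\le j\le k),$$
so that $A\bfm\in L_k(W)$. Relabelling by $A$ thus turns these functions $f_V$ into a pure family of depth
$c$. Hence $\oint |f_I|^r\d\bfalp \le D(c)\sum_V\oint |f_V|^r\d\bfalp$, and it remains to sum over $I$.
\end{proof}

\section{The conditioning step}
We recall the Hausdorff--Young inequality. If $\chi_1,\ldots ,\chi_l$ are distinct characters of a finite
abelian group $G$, and $1<q\le 2$ and $1/q+1/q'=1$, then for all complex numbers $z_i$ one has
\begin{equation}\label{3.1}
\frac{1}{|G|}\sum_{\beta\in G}\Bigl| \sum_{i=1}^lz_i\chi_i(\beta)\Bigr|^{q'}\le
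\Bigl( \sum_{i=1}^l|z_i|^q\Bigr)^{q'/q}.
\end{equation}
For our value of $q$, the conjugate exponent is $q'=r/k$. We apply (\ref{3.1}) to a product of $k$ pieces
drawn from distinct classes modulo $p$. For $1\le a\le N$, put
$$T_a=\oint \Bigl( \sum_{I\in \calI_a}|f_I|^q\Bigr)^n\d\bfalp .$$

\begin{lemma}\label{lemma3.1}
For a pure family of depth $N$, and $1\le a\le N$, one has
$$S_0\le (2k)^rS_1+C_1T_a.$$
\end{lemma}

\begin{proof}
At a given point, arrange the $p$ numbers $|f_U|$ $(U\in \calI_1)$ in decreasing order. From the $k$-th
onwards, each is at most the geometric mean of the first $k$. Consequently
\begin{equation}\label{3.2}
|f_\dbZ|^r\le (2k)^r\sum_{U\in \calI_1}|f_U|^r+(2p)^r\sum_{U_1,\ldots ,U_k}|f_{U_1}\cdots f_{U_k}|^{r/k},
\end{equation}
where the last sum is over $k$-tuples of distinct classes in $\calI_1$.

Fix such a tuple, and put $F=f_{U_1}\cdots f_{U_k}$. By (\ref{2.2}) and purity, when $I=\xi+p^a\dbZ$ all
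the frequencies of $f_I$ are congruent to $u\bfgam(\xi)$ modulo $p^a$. So for
$\bfbet\in G=(\dbZ/p^a\dbZ)^{k+1}$ we have
$$F(\bfalp+p^{-a}\bfbet)=\sum_{I_1,\ldots ,I_k}f_{I_1}(\bfalp)\cdots f_{I_k}(\bfalp)\,
e\bigl( up^{-a}\bfbet \cdot (\bfgam(\xi_1)+\ldots +\bfgam(\xi_k))\bigr) ,$$
where $I_i=\xi_i+p^a\dbZ$ runs over the classes contained in $U_i$.

The characters of $G$ occurring here are distinct. For suppose that $\xi_i,\eta_i\in U_i$ and
$\sum_i\bfgam(\xi_i)\equiv \sum_i\bfgam(\eta_i)\pmod{p^a}$. Since $p>k$, Newton's identities give
$$\prod_{j=1}^k(t-\xi_j)\equiv \prod_{j=1}^k(t-\eta_j)\pmod{p^a}.$$
Put $t=\eta_i$. The factors $\eta_i-\xi_j$ with $j\ne i$ are prime to $p$, and so
$\eta_i\equiv \xi_i\pmod{p^a}$.

We may therefore apply (\ref{3.1}), in which $q'/q=n/k$, to obtain
$$\frac{1}{|G|}\sum_{\bfbet\in G}|F(\bfalp+p^{-a}\bfbet)|^{r/k}\le
\prod_{i=1}^k\Bigl( \sum_{I_i\subseteq U_i}|f_{I_i}(\bfalp)|^q\Bigr)^{n/k}\le
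\Bigl( \sum_{I\in \calI_a}|f_I(\bfalp)|^q\Bigr)^n.$$
Integration gives $\oint |F|^{r/k}\d\bfalp \le T_a$, and the lemma follows from (\ref{3.2}).
\end{proof}

\section{The degree lowering step}
The inductive hypothesis is used only in the next lemma.

\begin{lemma}\label{lemma4.1}
Let $b\ge 1$, and let $h_I$ $(I\in \calI_b)$ be continuous functions on $\dbT^{k+1}$. Suppose that every
frequency $\bfm$ of $h_I$ satisfies
$$\bfm\in L_k(I),\quad p^{kb}\mid m_0\quad \text{and}\quad p^{b+1}\nmid m_1.$$
Then
$$\oint \Bigl| \sum_{I\in \calI_b}h_I\Bigr|^n\d\bfalp \ll p^{\mu b}\sum_{I\in \calI_b}\oint |h_I|^n\d\bfalp .$$
\end{lemma}

\begin{proof}
Fix $\alpha_0$, and regard the $h_I$ as functions of $(\alpha_1,\ldots ,\alpha_k)$. Consider the diagonal
map, independent of $I$, that takes $(m_1,\ldots ,m_k)$ to $\bfm'=(m'_0,\ldots ,m'_{k-1})$, where
$$m_j'=\frac{k!\,m_{j+1}}{(j+1)p^b}\quad (0\le j\le k-1).$$
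Write $\bfm^*=(0,m_1,\ldots ,m_k)$. Checking on monomials, we find that
$\bfm'[{\rm d}P/{\rm d}t]=k!\,p^{-b}\bfm^*[P]$ whenever $\deg P\le k$. Now let $\bfm$ be a frequency of
$h_I$, with $I=\xi+p^b\dbZ$. Since $p^{kb}\mid m_0$, we have $\bfm^*\in L_k(I)$, and hence
$$\bfm'[(t-\xi)^j]=\frac{k!}{j+1}\,p^{-b}\,\bfm^*[(t-\xi)^{j+1}]\in p^{jb}\dbZ\quad (0\le j\le k-1).$$
Thus $\bfm'$ is an integer vector lying in $L_{k-1}(I)$. Moreover, $m_0'=k!\,m_1/p^b$ is prime to $p$.
After relabelling by this map, the $h_I$ therefore form a family of degree $k-1$ and depth $b$. Apply
Theorem \ref{theorem2.1}(b) with the parameters $(k-1,n,\mu)$, and integrate over $\alpha_0$.
\end{proof}

We shall apply this lemma to truncations of $|f_I|^2$, rather than to $|f_I|^q$. The square gives access to
orthogonality, and integrating over the height of the truncation recovers the $r$-th moment.

\begin{lemma}\label{lemma4.2}
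For a pure family of depth $N$, and $1\le a\le N$, one has
$$T_a^{1/n}\ll ap^a\bigl( p^{(r/2-1)N}S_N\bigr)^{1/n}+a\sum_{b=a}^{N-1}\bigl( p^{\mu b}S_b\bigr)^{1/n}.$$
\end{lemma}

\begin{proof}
Write $\phi(z)=\min\{|z|^2,1\}$. For functions of $\bfalp$ and a further variable $y>0$, introduce the norm
$$\|F\|=\Bigl( \int_0^\infty \oint |F(\bfalp,y)|^ny^{r-1}\d\bfalp \d y\Bigr)^{1/n}.$$
Since $2n>r$, integrating first over $y$ shows that for every continuous $f$,
\begin{equation}\label{4.1}
\|\phi(f/y)\|^n=\Bigl( \frac1r+\frac1{2n-r}\Bigr) \oint |f|^r\d\bfalp .
\end{equation}

Let $R(\bfalp,y)$ be the number of classes $I\in \calI_a$ with $|f_I(\bfalp)|\ge y$. If $x_j$ is the $j$-th
largest of the numbers $|f_I(\bfalp)|$, then $R(\bfalp,y)\ge j$ for $0<y\le x_j$, whence
$$(jx_j^q)^n=j^nx_j^r\le r\int_0^\infty R(\bfalp,y)^ny^{r-1}\d y.$$
Take $n$-th roots, divide by $j$, and sum over $j\le p^a$. Since $\sum_{j\le p^a}1/j\ll a$, on raising to
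the power $n$ and integrating over $\bfalp$ we obtain
\begin{equation}\label{4.2}
T_a^{1/n}\ll a\|R\| .
\end{equation}

To estimate $R$, put $F_I=\phi(f_I/y)$ for every class $I$. Let $a\le b<N$, and let $E$ denote the average
over the translations $\alpha_1\mapsto \alpha_1+v/p^{b+1}$ $(1\le v\le p^{b+1})$. This operator retains
exactly the frequencies with $p^{b+1}\mid m_1$. Consider $I\in \calI_b$, and let $V=\eta+p^{b+1}\dbZ$ run
over the $p$ classes contained in $I$. By (\ref{2.2}) and purity, the frequencies of $f_V$ have
$m_1\equiv u\eta\pmod{p^{b+1}}$. These residues are distinct, so $E|f_I|^2=\sum_V|f_V|^2$, and therefore
\begin{equation}\label{4.3}
EF_I\le \min\Bigl\{ y^{-2}\sum_V|f_V|^2,\,1\Bigr\} \le \sum_VF_V.
\end{equation}

Now put
$$h_I=F_I-EF_I\quad \text{and}\quad H_b=\sum_{I\in \calI_b}h_I.$$
By purity, the frequencies of $|f_I|^2$ lie in the group $\{\bfm\in L_k(I):p^{kb}\mid m_0\}$. The same is
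true of any polynomial in $|f_I|^2$, and hence, by the Weierstrass approximation theorem, of $F_I$ for each
fixed $y$. The functions $h_I$ thus satisfy the hypotheses of Lemma \ref{lemma4.1}. We apply that lemma for
each $y$, and integrate. As $\|h_I\|\le 2\|F_I\|$, it follows from (\ref{4.1}) that
\begin{equation}\label{4.4}
\|H_b\|^n\ll p^{\mu b}\sum_{I\in \calI_b}\|F_I\|^n\ll p^{\mu b}S_b.
\end{equation}

By (\ref{4.3}), we have $\sum_{I\in \calI_b}F_I\le H_b+\sum_{V\in \calI_{b+1}}F_V$. Use this for
$b=a,\ldots ,N-1$ in turn. With $g=(\sum_{V\in \calI_N}|f_V|^2)^{1/2}$, the result is that
$$R\le \sum_{I\in \calI_a}F_I\le g^2/y^2+\sum_{b=a}^{N-1}|H_b|.$$
Since also $R\le p^a$, the term $g^2/y^2$ in this bound for $R$ may be replaced by $p^a\phi(g/y)$. The
triangle inequality, together with (\ref{4.1}) and (\ref{4.4}), now yields
$$\|R\|\ll p^a\Bigl( \oint g^r\d\bfalp \Bigr)^{1/n}+\sum_{b=a}^{N-1}\bigl( p^{\mu b}S_b\bigr)^{1/n}.$$
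Finally, H\"older's inequality gives $\oint g^r\d\bfalp \le p^{(r/2-1)N}S_N$, and the lemma follows from
(\ref{4.2}).
\end{proof}

\section{The inductive process}
We can now complete the passage from degree $k-1$ to degree $k$.

\begin{proof}[The proof of Theorem \ref{theorem2.1}]
For a pure family of depth $N$, Lemma \ref{lemma2.2} gives $S_b\le D(N-b)S_N$ for $0\le b<N$, and this is
trivial for $b=N$ because $D(0)=1$. Lemmata \ref{lemma3.1} and \ref{lemma4.2} therefore show that, for
$1\le a\le N$,
\begin{equation}\label{5.1}
\begin{aligned}
D(N)\le {}&(2k)^rD(N-1)+C_2(ap^a)^np^{(r/2-1)N}\\
&+C_2\Bigl( a\sum_{b=a}^{N-1}\bigl( p^{\mu b}D(N-b)\bigr)^{1/n}\Bigr)^n,
\end{aligned}
\end{equation}
where $C_2$ is independent of $a$ and $N$. Since $\mu<\lambda$, we may fix $a$ so large that
$$C_2\Bigl( a\sum_{b=a}^\infty p^{-(\lambda-\mu)b/n}\Bigr)^n\le \tfrac14.$$
Put $K=\max\{ p^{ra},\,4C_2(ap^a)^n\}$. We claim that $D(N)\le Kp^{\lambda N}$ for all $N$. For $N<a$ this
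follows from (\ref{2.3}). Suppose that $N\ge a$, and that the claim holds at all smaller depths. The first
term on the right of (\ref{5.1}) is at most $\frac12Kp^{\lambda N}$, because $p^\lambda>p>2(2k)^r$. The
second is at most $\frac14Kp^{\lambda N}$, because $\lambda\ge \frac12r-1$. The third is at most
$\frac14Kp^{\lambda N}$, by the choice of $a$. This proves the claim, and with it part (a).

For part (b), suppose that $\lambda>\frac12r-1$. Part (a) then holds with a slightly smaller exponent in
place of $\lambda$, so we may fix $c\ge 1$ with $D(c)\le p^{\lambda c}$. Put $Q=p^{kc}$. Given any family of
depth $N$, write $f_V=\sum_{u=1}^Qf_V^{(u)}$, where
$$f_V^{(u)}(\bfalp)=\frac1Q\sum_{v=1}^Qe(-uv/Q)f_V(\alpha_0+v/Q,\alpha_1,\ldots ,\alpha_k).$$
This function retains the frequencies of $f_V$ with $m_0\equiv u\pmod Q$, and its $L^r$ norm is at most
that of $f_V$. Since $Q$ is independent of $N$, it suffices to treat each family $(f_V^{(u)})$ separately.
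For such a family, Lemma \ref{lemma2.2} gives $S_b\le p^{\lambda c}S_{b+c}$ whenever $b+c\le N$. Taking
$l=\lfloor N/c\rfloor$, and using (\ref{2.3}) at the last step, we conclude that
$$S_0\le p^{\lambda lc}S_{lc}\le p^{\lambda N}p^{(r-1)c}S_N\ll p^{\lambda N}S_N.$$
This proves part (b), and completes the induction on $k$.
\end{proof}

\section{Strongly diagonal estimates}
It remains to specialise to the exponential sum in (\ref{1.1}).

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
By H\"older's inequality, the bound $J_{s,k}(X)\ll X^s$ for one value of $s$ implies it for all smaller
positive values. As $J_{1,1}(X)\le X$, this disposes of the case $k=1$. When $k\ge 2$ we have
$\sigma_k>2$, so we may suppose that $r=2s$ satisfies $\sigma_k+2\le r<2\sigma_k$. Then $\lambda=s-1$ is
admissible in Theorem \ref{theorem2.1}(a).

Fix a prime $p>2(2k)^r$. Given $X\ge 1$, choose $N$ with $X\le p^N<pX$, and put
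$$f_V(\bfalp)=\sum_{\substack{1\le x\le X\\ x\in V}}e(\bfalp\cdot \bfgam(x))\quad (V\in \calI_N).$$
This is a pure family, with $m_0=1$ throughout. Each sum has at most one term, so $S_N\le X$. Also
$|f_\dbZ|$ is independent of $\alpha_0$, so $S_0=J_{s,k}(X)$. Hence
$$J_{s,k}(X)\ll p^{(s-1)N}X\ll X^s,$$
as required.
\end{proof}

\begin{proof}[The proof of Corollary \ref{corollary1.2}]
We may suppose that $s\ge \sigma_k$ and $0<\eps<1$. Estimating the surplus factors in (\ref{1.1})
trivially, we deduce from Theorem \ref{theorem1.1} that
\[
J_{s,k}(X)\le X^{2(s-\sigma_k+\eps)}J_{\sigma_k-\eps,k}(X)\ll X^{2s-\sigma_k+\eps}.\qedhere
\]
\end{proof}

We end by checking that the theorems of \cite{Woo2017} are recovered in full. The ranges in Corollary 1.2
and Theorems 1.3 and 1.4 of that paper visibly lie below $\sigma_k$. Its Theorem 1.1 concerns $k\ge 7$ and
the integers $s$ with
$$1\le s\le k\rho-\tfrac12\rho(\rho-1)-\sum_{m=1}^{\rho-1}\frac{m(\rho-m)}{s-\rho-m},\qquad
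\rho=k-\lceil 2\sqrt k\rceil +2<k.$$
If such an integer had $s\ge \sigma_k$, then all the denominators would be positive, and the right hand side
would be at most $k+(k-1)+\ldots +(k-\rho+1)<\sigma_k$, a contradiction. So $s<\sigma_k$ here too, and
Theorem \ref{theorem1.1} applies. Finally, Corollary \ref{corollary1.2} gives
\cite[Theorem 1.5]{Woo2017} with $\Delta=0$.

\end{document}
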